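\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[mathscr]{eucal}
\usepackage[inner=3cm,outer=3cm,top=2.5cm,bottom=2.5cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{df}{Definition}[section]
\newtheorem{setting}[df]{Setting}
\theoremstyle{remark}
\newtheorem{rk}[df]{Remark}
\newtheorem{ex}[df]{Example}
\theoremstyle{plain}
\newtheorem{thm}[df]{Theorem}
\newtheorem{lm}[df]{Lemma}
\newtheorem{cor}[df]{Corollary}
\newtheorem{prop}[df]{Proposition}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}

\newcommand{\zP}{\mathscr P}\newcommand{\zQ}{\mathscr Q}\newcommand{\zR}{\mathscr R}
\newcommand{\zU}{\mathscr U}\newcommand{\zV}{\mathscr V}\newcommand{\zW}{\mathscr W}
\newcommand{\zE}{\mathscr E}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cD}{\mathcal D}
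\newcommand{\cM}{\mathcal M}\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}\newcommand{\cZ}{\mathcal Z}
\newcommand{\sF}{\mathsf F}\newcommand{\sG}{\mathsf G}\newcommand{\sH}{\mathsf H}
\newcommand{\sS}{\mathsf S}\newcommand{\sT}{\mathsf T}\newcommand{\sM}{\mathsf M}
\newcommand{\bE}{\mathbb E}\newcommand{\bP}{\mathbb P}\newcommand{\bR}{\mathbb R}
\newcommand{\bI}{\mathbb I}\newcommand{\fF}{\mathbf F}
\newcommand{\Diop}{\mathbf{Diop}}\newcommand{\Alg}{\mathbf{Alg}}
\newcommand{\CAlg}{\mathbf{CAlg}}\newcommand{\Fact}{\mathbf{Fact}}
\newcommand{\Mod}{\mathsf{Mod}}\newcommand{\Sh}{\mathsf{Sh}}
\newcommand{\Fin}{\mathsf{Fin}}\newcommand{\Gr}{\mathsf{Gr}}
\newcommand{\Frob}{\mathrm{Frob}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Nat}{Nat}
\DeclareMathOperator{\Map}{Map}\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\el}{el}
\DeclareMathOperator{\ev}{ev}\DeclareMathOperator{\id}{id}
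\DeclareMathOperator{\Tw}{Tw}\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator*{\colim}{colim}\DeclareMathOperator*{\holim}{holim}

\title{Dioperads, Verdier duality and additivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The homotopy algebras over a dg dioperad $\zP$ without constants form a symmetric monoidal $\infty$-category under direct sum. We classify factorization algebras with values in it: on a possibly singular space $X$, they are the $\zP$-algebras in a dioperad of sheaves on $X$ whose inputs are combined by $\otimes$ and whose outputs are combined by the Verdier dual product $\otimes^!$.

We deduce an additivity theorem for all such dioperads: $\zP$-algebras are equivalent, $SO(d)$-equivariantly, to $\bE_d$-algebras in algebras over the twist $\zP\{-d\}$ of Melani and Pourcelot. Under this equivalence modules become coisotropic structures, which extends the integration of dioperadic algebras to manifolds with boundary. Finally, we construct the AKSZ field theory of any shifted Poisson derived Artin stack on oriented cobordisms, with values in coisotropic correspondences.
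\end{abstract}

\tableofcontents

\section{Introduction}

Additivity theorems describe how an algebraic structure changes when dimensions are added to the space on which it lives. The model is the theorem of Dunn and Lurie, according to which $\bE_d$-algebras in $\bE_m$-algebras are $\bE_{d+m}$-algebras \cite[Theorem 5.1.2.2]{HA}. Its classical limit, due to Safronov \cite{Saf} and Rozenblyum, identifies $\bE_d$-algebras in $\bP_m$-algebras with $\bP_{d+m}$-algebras. The theory of shifted coisotropic structures rests on this last result \cite{CPTVV,MS,HMS}.

Dioperads encode structures whose operations have several inputs and several outputs and are composed along trees. Lie bialgebras, double Poisson algebras and formal shifted Poisson structures are of this kind. In \cite{MP}, Melani and Pourcelot attach to a dioperad $\zP$ a twist $\zP\{-d\}$, and show that an oriented right adjoint between rigid symmetric monoidal $1$-categories turns $\zP$-algebras into $\zP\{-d\}$-algebras. Their guiding example is the cohomology of local systems on a closed oriented $d$-manifold. They point to Verdier duality as a reason for dioperads to occur in geometry. They also expect a homotopy coherent, relative form of their construction, which should produce coisotropic structures in the Poisson AKSZ theory.

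We show that this integration procedure, once it is made local, becomes an \emph{equivalence}, and that the equivalence is the smooth case of a statement about singular spaces.

We begin from a simple remark. The direct sum of two $\zP$-algebras is a $\zP$-algebra, with block diagonal operations. For algebras over an operad this is the product and for coalgebras it is the coproduct, but for bialgebras it is neither. We obtain a symmetric monoidal $\infty$-category $(\Alg_\zP,\oplus)$, and we may consider factorization algebras on a space $X$ with values in it. Such an object is a cosheaf of complexes whose values are homotopy $\zP$-algebras, coherently in the open set, and in which disjoint open sets do not interact. These objects form an $\infty$-category $\Fact_X(\zP)$.

We work over a field of characteristic zero, and every operation of a dioperad is required to have at least one input. There is no other hypothesis on $\zP$. We write $\delta\colon X\to X^n$ for the diagonal.

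\begin{thmintro}[Thm. \ref{thm:verdier}]\label{thm:A}
Let $X$ be a locally compact, locally connected, second countable Hausdorff space of finite dimension. There is a dg dioperad $\zV_X$ whose colors are all complexes of sheaves on $X$, with operations
\[
\zV_X(F_1,\dots,F_m;G_1,\dots,G_n)\simeq
\Hom\bigl(F_1\otimes\dots\otimes F_m,\ \delta^!(G_1\boxtimes\dots\boxtimes G_n)\bigr),
\]
such that $\Fact_X(\zP)^\simeq\simeq\Map(\zP,\zV_X)$ naturally in the dg dioperad $\zP$.
\end{thmintro}

On cohomology, composition in $\zV_X$ is the one given by the six operations. Thus $\zV_X$ is a dg enhancement of the dioperad defined by Verdier duality, and Theorem \ref{thm:A} characterizes it by a universal property which mentions only direct sums and disjoint open sets.

On an oriented $d$-manifold, $\delta^!$ and $\delta^*$ differ on local systems by a shift of $d(n-1)$, which is exactly the twist of \cite{MP}. This leads to our second result.

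\begin{thmintro}[Thm. \ref{thm:add}, Cor. \ref{cor:manifold}]\label{thm:B}
For every dg dioperad $\zP$ there is a symmetric monoidal equivalence
\[
\Phi_d\colon\Alg_\zP\xrightarrow{\ \simeq\ }\Alg_{\bE_d}\bigl(\Alg_{\zP\{-d\}}\bigr),
\]
which is $SO(d)$-equivariant for the trivial action on the source. For an oriented $d$-manifold $M$, local systems of $\zP$-algebras on $M$ are equivalent to locally constant factorization $\zP\{-d\}$-algebras on $M$, by $A\mapsto\Gamma_c(-;A)$.
\end{thmintro}

Applying Theorem \ref{thm:A} to a half-line gives the relative theory. We call a subcomplex $W$ of a $\zP$-algebra $V$ \emph{coisotropic} if all the maps $W^{\otimes m}\to(V/W)^{\otimes n}$ induced by operations vanish, in a homotopy coherent sense (Definition \ref{df:cois}).

\begin{thmintro}[Thm. \ref{thm:modules}, Thm. \ref{thm:relative}]\label{thm:C}
Modules over $\Phi_1(A)$ are the same as coisotropic subcomplexes of $A$. If $M$ is a compact oriented manifold of dimension $d\geq2$ and $A$ is a local system of $\zP$-algebras on $M$, then
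\[
C^*(M;A)\longrightarrow C^*(\partial M;A)
\]
is coisotropic for the $\zP\{1-d\}$-algebra structure of the target. Gluing manifolds along their boundary corresponds to the relative tensor product of modules.
\end{thmintro}

The equivariance in Theorem \ref{thm:B} holds because a certain space of structures is discrete. In the last section we run a similar argument for the Poisson operads, using the theorem of Safronov and Rozenblyum in place of Theorem \ref{thm:B}. It confirms the expectation of \cite{MP} on coisotropic structures when the source is a manifold.

\begin{thmintro}[Thm. \ref{thm:aksz}]\label{thm:D}
Let $\cX$ be an $s$-shifted Poisson derived Artin stack locally of finite presentation. For every $d\geq1$, factorization homology of its Poisson structure lifts $N\mapsto\Map(N_B,\cX)$ to a symmetric monoidal functor from the oriented $d$-dimensional cobordism category to the category of $(s-d+1)$-shifted Poisson stacks and coisotropic correspondences.
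\end{thmintro}

\paragraph{Related works and vistas.}
Besides \cite{MP}, the closest work is that of Johnson-Freyd. In \cite{JF14} he constructs a quasilocal homotopy Frobenius structure on the cochains of an oriented manifold, and in \cite{JF16} he extends it to manifolds with boundary and to coisotropic boundary conditions in formal targets. The degree argument of Lemma \ref{lm:frob} follows his, and the two-colored dioperad in the proof of Theorem \ref{thm:modules} is taken from \cite{JF16}. These papers construct local structures, whereas the theorems above classify them.

When $\zP$ is an operad, $\Phi_1$ is the loop functor. This case is known, and for Lie algebras it is treated in \cite{GR,Saf}; see also \cite{Knu}. For Lie bialgebras, Theorem \ref{thm:B} is a Koszul dual counterpart of Poisson additivity, whose proof in \cite{Saf} passes through Lie bialgebras. Our proof uses no Koszul duality, which is why it applies to every dioperad. The interplay between the two tensor products of sheaves is studied in \cite{BD,BoD}, and the passage from two tensor products to a dioperad is due to \cite{CS}.

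The symplectic AKSZ construction with boundary is due to Calaque \cite{Cal}, and it was fully extended in \cite{CHS}. Tomi\'c \cite{Tom} proved the Poisson AKSZ theorem for oriented sources without boundary. Haugseng, Melani and Safronov \cite{HMS} obtained \emph{framed} extended field theories from Poisson stacks, assuming the cobordism hypothesis and a comparison of Morita categories. The quantization of Betti mapping stacks in \cite{FGK} also uses framings. Theorem \ref{thm:D} is oriented and unconditional. We do not upgrade it to a functor of $(\infty,d)$-categories, nor compare its Poisson structures with those of \cite{Tom}, and we do not treat algebraic sources.

\subsection*{Notations and conventions}

\paragraph*{On complexes.}
We fix a field $k$ of characteristic zero and grade cohomologically. The $\infty$-category of complexes is $\Mod_k$, and $\cA^\simeq$ is the space of objects of an $\infty$-category $\cA$. The symbols $\Hom$ and $\Nat_J$ denote derived complexes of morphisms and of natural transformations. For strict diagrams $\sS,\sT$ on a poset $J$, we compute $\Nat_J(\sS,\sT)$ as the product totalization $C(J;\sS,\sT)$ of the cosimplicial complex
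\[
C^p(J;\sS,\sT)=\prod_{j_0\leq\dots\leq j_p}\Hom(\sS(j_0),\sT(j_p)).
\]

\paragraph*{On dioperads.}
Dioperads are colored and enriched in complexes. They have operations with $m\geq1$ inputs and $n\geq0$ outputs; Remark \ref{rk:constants} shows that the restriction on $m$ is needed. Sets of colors may belong to a larger universe. The Hadamard product is written $\otimes$, and its unit $\Frob$ has one color and the complex $k$ in each arity. Following \cite{MP}, the twist $\zP\{-d\}=\Frob\{-d\}\otimes\zP$ is obtained by tensoring the operations with $n$ outputs by $k[-d]^{\otimes n}\otimes k[d]$. Twisting is invertible.

\paragraph*{On sheaves.}
A space is \emph{admissible} if it satisfies the hypotheses of Theorem \ref{thm:A}, dimension meaning covering dimension. Open subsets and finite products of admissible spaces are admissible. We write $\Sh(X)$ for the $\infty$-category of $\Mod_k$-valued sheaves; its equivalences are detected on stalks \cite[\S7.2]{HTT}. We put $F_c(U)=\Gamma_c(U;F)$. Verdier duality states that $F\mapsto F_c$ is an equivalence from sheaves to cosheaves \cite[Theorem 5.5.5.1]{HA}. For base change and the K\"unneth formula we refer to \cite{Vol}. Manifolds are smooth.

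\section{Algebras over dioperads and direct sums}

This section sets up the symmetric monoidal $\infty$-category $\Alg_\zP$ and records the formal properties that we need.

\subsection{Recollections on the homotopy theory of dioperads}

Dioperads carry a model structure whose weak equivalences are the morphisms that are quasi-isomorphisms on operations and essentially surjective on homotopy categories \cite{Yau}. Let $\Diop$ be the associated $\infty$-category. For a set $S$, let $\bI_S$ be the dioperad with colors $S$ whose operations are the multiples of identities. Then $\zQ^\simeq:=\Map(\bI_{\{*\}},\zQ)$ is the space of objects of the dg category underlying $\zQ$ \cite{Toe}. We call it the space of colors.

Given a family $c=(c_s)_{s\in S}$ of colors of $\zQ$, let $c^*\zQ$ be the $S$-colored dioperad of operations between them. This is a right Quillen functor from dioperads under $\bI_S$ to $S$-colored dioperads. Hence it preserves homotopy limits, and for $\zP$ with colors $S$ there is a fibre sequence
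\begin{equation}\label{eqn:fibre}
\Map_S(\zP,c^*\zQ)\longrightarrow\Map(\zP,\zQ)\longrightarrow(\zQ^\simeq)^S,
\end{equation}
where $\Map_S$ is the mapping space of $S$-colored dioperads. In particular, limits in $\Diop$ are computed on spaces of colors and on complexes of operations.

\begin{lm}\label{lm:discrete}
Let $\zR$ and $\zQ$ be $S$-colored dioperads, with $\zR$ concentrated in degree $0$ and $H^{<0}\zQ=0$. Then $\Map_S(\zR,\zQ)$ is the discrete set of morphisms $\zR\to H^0\zQ$.
\end{lm}
\begin{proof}
The truncation $\tau^{\leq0}$ is right adjoint to the inclusion of nonpositively graded dioperads, so we may replace $\zQ$ by $\tau^{\leq0}\zQ\simeq H^0\zQ$. Among nonpositively graded dioperads, $H^0$ is left adjoint to the inclusion of the ordinary category of dioperads in degree $0$.
\end{proof}

\subsection{The symmetric monoidal \texorpdfstring{$\infty$}{infinity}-category of algebras}

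Consider the dg category of sequences $V_0\hookrightarrow\dots\hookrightarrow V_q$ of injective maps of complexes, with strictly commuting morphisms and the termwise tensor product. These sequences are projectively cofibrant, so this dg category models $\Fun([q],\Mod_k)$. Let $\zU_q$ be its underlying dioperad, whose operations are the morphisms between tensor products. For a family $V$ of colors we write $\End(V)=V^*\zU_q$.

Given operations $f\colon\bigotimes_iV_i\to\bigotimes_jW_j$ and $f'\colon\bigotimes_iV'_i\to\bigotimes_jW'_j$, their \emph{block sum} is
\[
f\boxplus f'\colon\ \bigotimes_i(V_i\oplus V_i')\longrightarrow\bigotimes_iV_i\oplus\bigotimes_iV_i'
\xrightarrow{f\oplus f'}\bigotimes_jW_j\oplus\bigotimes_jW'_j\longrightarrow\bigotimes_j(W_j\oplus W'_j).
\]
When two block sums are composed along an edge, the mixed terms vanish. So $\boxplus$ is a morphism $\zU_q\times\zU_q\to\zU_q$, and it makes $\zU_q$ a commutative monoid. We obtain a diagram of dioperads $(q,I_+)\mapsto\zU_q^I$ on $\Delta^{\mathrm{op}}\times\Fin_*$. We make it strict in the usual way, by equipping each $I$-tuple of colors with a choice of its partial sums.

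\begin{df}
For a dioperad $\zP$, we let $\Alg_\zP$ be the commutative monoid in simplicial spaces $(q,I_+)\mapsto\Map(\zP,\zU_q^I)$.
\end{df}

\begin{lm}\label{lm:alg}
Let $\zP$ have colors $S$.
\begin{enumerate}
\item $\Alg_\zP$ is a complete Segal space, hence a symmetric monoidal $\infty$-category. The forgetful functor to $(\Mod_k^S,\oplus)$ is symmetric monoidal and conservative.
\item $\Alg_\zP$ has sifted colimits. They are preserved by the forgetful functor and by $\oplus$. The unit $0$ is initial.
\end{enumerate}
\end{lm}
\begin{proof}
For $\zP=\bI_S$ we get $\Mod_k^S$. In general, by \eqref{eqn:fibre}, the space of $q$-simplices over $V\colon[q]\to\Mod_k^S$ is $\Map_S(\zP,\End(V))$. The dioperad $\End(V)$ is the pullback of its analogues for $[0,1]$ and $[1,q]$ over the one for $\{1\}$. Restriction from $[1,q]$ to $\{1\}$ is surjective, so this is a homotopy pullback, and the Segal condition follows. If $V_0\to V_1$ is a quasi-isomorphism, then so is $\End(V_0\to V_1)\to\End(V_0)$. Hence the degeneracy identifies the space of objects with the space of edges lying over equivalences. This gives completeness and conservativity.

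For any $\infty$-category $J$ we have $\Map(J,\Alg_\zP)=\Map(\zP,\zU_J)$, where $\zU_J=\lim_{[q]\to J}\zU_q$. The colors of $\zU_J$ are the functors $J\to\Mod_k$, and its operations are the complexes $\Nat_J(\bigotimes V_i,\bigotimes W_j)$. Let $J$ be sifted or empty, let $A\colon J\to\Alg_\zP$ be a diagram, and extend its underlying diagram to a colimit cone $V$. Every nonempty tensor product of components of $V$ is again a colimit cone. Therefore, for $J'=\emptyset$ or $[0]$ and any extension of $V$ to $J^\triangleright\star J'$, restriction to $J\star J'$ is an equivalence on endomorphism dioperads. The case $J'=\emptyset$ extends $A$ to a cone over $V$, and the case $J'=[0]$ shows that this cone is a colimit. Compatibility with $\oplus$ is checked on underlying complexes.
\end{proof}

The tensor product of complexes defines morphisms $\zU_q^I\otimes\zU_q^{I'}\to\zU_q^{I\times I'}$. They are natural in $q$, $I_+$ and $I'_+$ up to the distributivity isomorphisms, which are coherent. They induce a pairing
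\begin{equation}\label{eqn:pairing}
\otimes\colon\Alg_\zR\times\Alg_\zP\longrightarrow\Alg_{\zR\otimes\zP}
\end{equation}
which is symmetric monoidal and preserves sifted colimits in each variable.

\section{Factorization algebras as morphisms of dioperads}

The aim of this section is to prove Theorem \ref{thm:A}.

\subsection{The topological setting}

\begin{setting}
Let $X$ be an admissible space, and let $\cB$ be a basis consisting of nonempty connected open sets. We regard $\cB$ as an operad, with one operation $(B_1,\dots,B_r)\to B$ when the $B_i$ are pairwise disjoint and contained in $B$, and none otherwise; here $r\geq0$. Let $\cD$ be the poset of finite disjoint unions of members of $\cB$, including $\emptyset$.
\end{setting}

\begin{lm}\label{lm:basis}
If $\cB'$ is any basis of an admissible space $Y$ and $F\in\Sh(Y)$, then $\colim_{B\in\cB'}F_c(B)\simeq F_c(Y)$.
\end{lm}
\begin{proof}
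Let $k_B$ be the constant sheaf on $B$ extended by zero. The members of $\cB'$ containing a given point form a cofiltered poset, so $\colim_Bk_B\to k_Y$ is an equivalence on stalks. Now apply $\Gamma_c(Y;F\otimes-)$.
\end{proof}

Thus a cosheaf is left Kan extended from $\cB$, and $F\mapsto F_c|_\cB$ embeds $\Sh(X)$ fully faithfully in $\Fun(\cB,\Mod_k)$. Since $\oplus$ is the coproduct of complexes, the latter is also $\Alg_\cB(\Mod_k,\oplus)$ \cite[Proposition 2.4.3.9]{HA}.

\begin{df}
A \emph{factorization $\zP$-algebra} on $X$ is a $\cB$-algebra in $(\Alg_\zP,\oplus)$ whose underlying functor $\cB\to\Mod_k$, in each color, is of the form $F_c|_\cB$. We call $F$ the \emph{underlying sheaf}. These objects span a full subcategory $\Fact_X(\zP)\subset\Alg_\cB(\Alg_\zP)$.
\end{df}

\subsection{The Verdier dioperad}

\begin{thm}\label{thm:verdier}
The functor $\zP\mapsto\Fact_X(\zP)^\simeq$ is represented by a dioperad $\zV_X$ with the following properties.
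\begin{enumerate}
\item Its underlying dg category is $\Sh(X)$. With $F=F_1\otimes\dots\otimes F_m$ and $G=G_1\boxtimes\dots\boxtimes G_n$,
\begin{equation}\label{eqn:operations}
\zV_X(\underline F;\underline G)\ \simeq\ \Nat_\cB\Bigl(F_c,\bigotimes_j(G_j)_c\Bigr)\ \simeq\ \Hom(\delta_!F,G).
\end{equation}
\item For $B\in\cB$, the evaluation $\ev_B\colon\zV_X\to\zU_0$ sends $\varphi\colon\delta_!F\to G$ to
\[
\bigotimes_i(F_i)_c(B)\xrightarrow{\ \cup\ }F_c(B)\xrightarrow{\ \varphi\ }G_c(B^n)\simeq\bigotimes_j(G_j)_c(B).
\]
\item Let $\varphi\colon\delta_!F\to G\boxtimes L$ and $\psi\colon\delta_!(L\otimes F')\to G'$ be cohomology classes of operations. Let $\varphi'\colon\delta_!(F\otimes F')\to G\boxtimes(L\otimes F')$ be the tensor product of $\varphi$ with the pullback of $F'$ from the last factor. Then $\psi\circ_L\varphi=(\id\boxtimes\psi)\circ(\id\times\delta)_!\varphi'$.
\end{enumerate}
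More generally, for a poset $J$ the functor $\zP\mapsto\Map(J,\Fact_X(\zP))$ is represented by a dioperad $\zV_X^J$. Its colors are the $J$-diagrams of sheaves, and its operations are the complexes $\Hom(\delta_!F,G)$ computed in $J$-diagrams.
\end{thm}

\paragraph*{Strategy of proof of Theorem \ref{thm:verdier}.}
We write $\zV_X$ as a limit of the dioperads $\zU_q^I$, and show that its operations are the block diagonal cochains on $\cD$. An explicit homotopy retracts these onto cochains on a basis of $X^m$. There the block diagonal condition becomes a condition of support along the diagonal, and Verdier duality applies.

\begin{proof}
A \emph{$q$-chain} is a sequence $\sigma=(U_0\subset\dots\subset U_q)$ in $\cD$. It is \emph{connected} if $U_q\in\cB$, and two chains are \emph{disjoint} if their last terms are. Every chain is uniquely a disjoint union of connected chains, namely the chains $\sigma\cap B$ for $B\in\pi_0U_q$.

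\paragraph{Step 1: construction of $\zV_X$.}
Let $K_{q,I}$ be the set of $I$-tuples of pairwise disjoint $q$-chains. Taking unions makes $K$ a functor on $\Delta^{\mathrm{op}}\times\Fin_*$. We write $\el$ for categories of elements, and we use the following fact twice.

\smallskip\noindent
$(*)$ \emph{Let $\sM$ be a functor from $\el K_q$ to a complete $\infty$-category. Suppose that $\sM(\Sigma)\simeq\prod_{\tau\in\Sigma}\sM(\tau)$ for every tuple $\Sigma$ of pairwise disjoint connected chains. Then $\lim\sM\simeq\prod_\tau\sM(\tau)$, the product being over all connected $q$-chains.}
\smallskip

To see this, order the finite sets $\Sigma$ of pairwise disjoint connected chains by reverse inclusion. This poset maps to $\el K_q$. There is a morphism from $\Sigma$ to a tuple $(\sigma_i)$ exactly when $\Sigma$ contains all the connected pieces of the $\sigma_i$, and it is then unique. These $\Sigma$ have a smallest element, so the poset is initial in $\el K_q$. On this poset $\sM$ is right Kan extended from the singletons, which proves $(*)$.

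Let $\cA$ be a symmetric monoidal $\infty$-category, viewed as a functor from $\Delta^{\mathrm{op}}\times\Fin_*$ to spaces. Then $\Alg_\cB(\cA)^\simeq=\Map(\mathrm{Env},\cA)$, where $\mathrm{Env}$ is the symmetric monoidal envelope of $\cB$, whose objects are the finite families of members of $\cB$. Passing to connected components defines a map $K\to\mathrm{Env}$. A string of $q$ morphisms in $\mathrm{Env}$ splits along the members of its last family, so $\mathrm{Env}_q$ is the free commutative monoid in spaces on the set of connected $q$-chains. By $(*)$, the map $K_q\to\mathrm{Env}_q$ induces an equivalence on maps into any commutative monoid. The end formula for natural transformations over $\Delta$ now gives
\[
\Alg_\cB(\cA)^\simeq\simeq\Map(K,\cA).
\]
Hence $\zP\mapsto\Alg_\cB(\Alg_\zP)^\simeq$ is represented by $\zW=\lim_{\el K}\zU_q^I$. Its space of colors is $\Fun(\cB,\Mod_k)^\simeq$. We define $\zV_X$ as the full subdioperad on the colors $F_c|_\cB$.

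\paragraph{Step 2: operations are block diagonal cochains.}
Represent each $(F_i)_c|_\cB$ by a strict diagram $\sF_i$ obtained by attaching representable cells, and extend it to $\cD$ by direct sums. Each cell is attached at a nonempty connected open set, and $\sF_i(U)$ has as a basis the cells attached at open sets contained in $U$. So all transition maps of $\sF_i$ on $\cD$ are injective, and $\sF_i$ defines a strictly compatible family of colors in the diagram defining $\zW$. Choose $\sG_j$ in the same way, and put
\[
\sS=\bigotimes_i\sF_i,\qquad\sT=\bigotimes_j\sG_j .
\]
The complex $\zW(\underline F;\underline G)$ is the homotopy limit, over $(q,I,(\sigma_a))\in\el K$, of the products over $a\in I$ of the complexes of strict transformations $\sS\sigma_a\to\sT\sigma_a$. Since $\sS\sigma_a$ is cofibrant, each factor embeds quasi-isomorphically in $C([q];\sS\sigma_a,\sT\sigma_a)$. These embeddings commute with restrictions and with block sums.

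Fix a cosimplicial degree $p$. For a $p$-chain $\tau=(U_0\subset\dots\subset U_p)$ put $\sM(\tau)=\Hom(\sS(U_0),\sT(U_p))$, and extend $\sM$ to $\el K_p$ by products and block sums. In degree $p$ we are taking the homotopy limit of
\[
(q,I,(\sigma_a))\longmapsto\prod_{\alpha\colon[p]\to[q]}\ \prod_{a\in I}\sM(\alpha^*\sigma_a).
\]
This is the right Kan extension of $\sM$ along $\el K_p\to\el K$, both strictly and homotopically. Indeed, the relevant comma category has one component for each $\alpha$, and each component has an initial object. By $(*)$, the limit and the homotopy limit are both the product of the $\sM(\tau)$ over connected $\tau$. We conclude that $\zW(\underline F;\underline G)$ is quasi-isomorphic to the subcomplex
\[
C_\boxplus\subset C(\cD;\sS,\sT)
\]
of cochains such that $c(\sigma\sqcup\sigma')=c(\sigma)\boxplus c(\sigma')$ for all disjoint chains $\sigma,\sigma'$.

\paragraph{Step 3: passage to a basis of $X^m$.}
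Let $\cB_m$ be the poset of tuples $f=(B_1,\dots,B_m)$ of members of $\cB$ which are pairwise equal or disjoint. The constant tuples form an upward closed copy of $\cB$. Define two functors on $\cB_m$ by
\[
\sH(f)=\bigotimes_i\sF_i(B_i),\qquad
\widetilde\sT(f)=\begin{cases}\sT(B)&\text{if }f=(B,\dots,B),\\0&\text{otherwise.}\end{cases}
\]
Let $\cD_m$ be the poset of pairs $(U,f)$ with $U\in\cD$ and $f\in(\pi_0U)^m$, ordered by inclusion. There are functors $\pi\colon\cD_m\to\cB_m$ and $\iota\colon\cB_m\to\cD_m$, given by $\pi(U,f)=f$ and $\iota(f)=(\bigcup_iB_i,f)$. They satisfy $\pi\iota=\id$ and $\iota\pi\leq\id$.

We have $\sS(U)=\bigoplus_f\sH(f)$, the sum being over $f\in(\pi_0U)^m$. A chain in $\cD$ together with such an $f$ for its first term is the same as a chain in $\cD_m$. So a cochain $c\in C(\cD;\sS,\sT)$ has one component
\[
c(x_0,\dots,x_p)\colon\sH(f_0)\to\sT(U_p)
\]
for each chain $x_r=(U_r,f_r)$ in $\cD_m$. It belongs to $C_\boxplus$ exactly when the following hold:
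\begin{enumerate}
\item[(a)] each component takes values in $\widetilde\sT(f_p)\subset\sT(U_p)$;
\item[(b)] if $f_p=(B,\dots,B)$, the component is unchanged when every $U_r$ is replaced by $U_r\cap B$.
\end{enumerate}
Condition (a) says that $c\in C(\cD_m;\pi^*\sH,\pi^*\widetilde\sT)$. On this complex, the relation $\iota\pi\leq\id$ gives the usual prism homotopy between $\pi^*\iota^*$ and the identity:
\[
(hc)(x_0,\dots,x_p)=\sum_{r=0}^p(-1)^r\,c(\iota\pi x_0,\dots,\iota\pi x_r,x_r,\dots,x_p).
\]
The image of $\pi^*$ satisfies (b). Moreover $h$ preserves (b), because every chain in the sum ends with $x_p$, and intersecting with $B$ does not change the terms $\iota\pi x_r$. Hence $\pi^*$ and $\iota^*$ are inverse homotopy equivalences
\[
C_\boxplus\simeq C(\cB_m;\sH,\widetilde\sT)=\Nat_{\cB_m}(\sH,\widetilde\sT).
\]

\paragraph{Step 4: Verdier duality.}
Put $E=F_1\boxtimes\dots\boxtimes F_m$, and let $|f|=B_1\times\dots\times B_m$. By the K\"unneth formula, $\sH(f)\simeq E_c(|f|)$. Restriction to the diagonal gives a cofibre sequence of functors on $\cB_m$
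\[
E_c\bigl(|f|\smallsetminus\delta(X)\bigr)\longrightarrow\sH(f)\longrightarrow F_c(B_1\cap\dots\cap B_m).
\]
Since $X$ is Hausdorff, the sets $|f'|$ with $f'\leq f$ nonconstant form a basis of $|f|\smallsetminus\delta(X)$. By Lemma \ref{lm:basis}, the first functor is left Kan extended from the nonconstant tuples. As $\widetilde\sT$ vanishes on these, the complex of transformations from the first functor to $\widetilde\sT$ is zero. The third functor vanishes on nonconstant tuples, so it is left Kan extended from the upward closed subposet $\cB$. Therefore
\[
\Nat_{\cB_m}(\sH,\widetilde\sT)\simeq\Nat_\cB(F_c,\sT).
\]

Next, $\sT$ is the restriction of the cosheaf $G_c$ along the functor $B\mapsto B^n$ from $\cB$ to the open sets of $X^n$. By Lemma \ref{lm:basis}, the left Kan extension of $F_c$ along this functor is
\[
O\longmapsto\colim_{B^n\subset O}F_c(B)\simeq F_c(\delta^{-1}O)=(\delta_!F)_c(O).
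\]
By Verdier duality, $\Nat_\cB(F_c,\sT)\simeq\Hom(\delta_!F,G)$. This proves \eqref{eqn:operations}. For $m=n=1$, Step 3 says that the restriction $\zW\to\zU_\cB$ is an equivalence of underlying dg categories, which completes (1). The operation obtained by evaluation at $B$ is the component of $\sH\to\widetilde\sT$ at $(B,\dots,B)$, which gives (2).

\paragraph{Step 5: composition.}
The embeddings of Step 2 carry composition of strict transformations to the cup product of cochains, compatibly with restrictions and block sums. So composition along $L$ is computed by the cup product in $C_\boxplus$. Represent $\varphi$ and $\psi$ by cocycles in the image of $\pi^*$, and apply $\iota^*$ to their product. The result is a composite of natural transformations on $\cB_{m+m'}$, where $m'$ is the number of factors of $F'$. Write a tuple as $(f,f')$, let $E'$ be the external product of the factors of $F'$, and let $B'$ be the intersection of the members of $f'$. The composite vanishes unless $f=(B,\dots,B)$. On such tuples it is restriction to the diagonal of $X^m$, followed by
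\[
F_c(B)\otimes E'_c(|f'|)\xrightarrow{\ \varphi\ }G_c(B^n)\otimes L_c(B)\otimes E'_c(|f'|)
\longrightarrow G_c(B^n)\otimes(L\otimes F')_c(B\cap B'),
\]
followed by $\id\otimes\psi$. Both displayed arrows come from maps of sheaves on $X^n\times X^{1+m'}$. The first is $\varphi\boxtimes\id$, and the second is restriction to the closed subset $X^n\times\delta(X)$. By naturality of restriction, their composite is restriction to $(F\otimes F')_c(B\cap B')$ followed by $\varphi'$. By Step 4 this is (3).

\paragraph{Step 6: parameters.}
We have $\Map(J,\Alg_\cB(\cA))\simeq\Map(K\times NJ,\cA)$, where $NJ$ is the nerve. In each simplicial degree, $K_q\times N_qJ$ is a disjoint union of copies of $K_q$, so $(*)$ applies to each copy. Steps 2--4 then hold as written, with the posets $\cB,\cD,\cB_m,\cD_m$ multiplied by $J$.
\end{proof}

\begin{rk}\label{rk:natural}
Every step of the proof is natural for inclusions of bases. Hence $\zV_X$ and $\Fact_X(\zP)$ do not depend on $\cB$, and restriction to an open subset acts on \eqref{eqn:operations} by restriction of sheaves. The pairing \eqref{eqn:pairing} induces morphisms $\zV_X\otimes\zU_q\to\zV_X^{[q]}$. They tensor cochains with strict maps, so on \eqref{eqn:operations} they are given by the tensor product of morphisms.
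\end{rk}

The universal property gives integration along the fibres of an arbitrary map.

\begin{cor}\label{cor:push}
For every continuous map $g\colon X\to Y$ of admissible spaces, $g_!$ lifts to functors $\Fact_X(\zP)\to\Fact_Y(\zP)$, and hence to a morphism of dioperads $\zV_X\to\zV_Y$.
\end{cor}
\begin{proof}
Take for $\cB$ all nonempty connected open sets. For any open $O\subset X$, the members of $\cD$ contained in $O$ then form a filtered poset. By Lemma \ref{lm:alg}, a factorization $\zP$-algebra has an operadic left Kan extension to the operad of all open sets \cite[\S3.1.3]{HA}. Its value on $O$ is the colimit over this poset, and has underlying complex $F_c(O)$. Restrict this extension along $g^{-1}$. The result has underlying sheaf $g_!F$, and the construction is natural in $\zP$.
\end{proof}

\section{Additivity for dioperads}

We now specialize to manifolds and prove Theorem \ref{thm:B}. Throughout, $d\geq1$.

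\subsection{The twist from an orientation}

For a connected oriented $d$-manifold $M$, let $\zE_M$ be the one-colored dioperad of operations on the constant sheaf in $\zV_M$.

\begin{lm}\label{lm:frob}
The space of morphisms $\Frob\{-d\}\to\zE_M$ of one-colored dioperads is discrete, and restriction to a connected open subset is a bijection on it. The orientation determines such a morphism, which is an equivalence for $M=\bR^d$. If $M$ is closed, a morphism is determined by the operations that it induces on $H^*(M)$.
\end{lm}
\begin{proof}
By \eqref{eqn:operations}, $\zE_M(m,n)\simeq\Hom(k,\delta^!k)\simeq C^*(M)[-d(n-1)]$. So $\zE_M\{d\}$ has no negative cohomology, and Lemma \ref{lm:discrete} gives discreteness. The lowest cohomology of $\zE_M(m,n)$ is a line, spanned by the Gysin class of $\delta$. Restriction to a connected open subset is an isomorphism on these lines.

Suppose that $M$ is closed. By Theorem \ref{thm:verdier}(2), the Gysin class acts on $H=H^*(M)$ as the cup product $H^{\otimes m}\to H$ followed by the Gysin map $H\to H^{\otimes n}$. This operation is nonzero. So $\ev_M$ embeds the dioperad of lowest cohomology groups in $\End(H)$, which proves the last claim. Under Poincar\'e duality, the operation corresponds up to sign to the graded symmetric form
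\[
H^{\otimes(m+n)}\to k[-d],\qquad a_1\otimes\dots\otimes a_{m+n}\mapsto\int_Ma_1\cdots a_{m+n}.
\]
Contracting two such forms along one variable gives a third. This is the classical $\Frob\{-d\}$-algebra structure of $H$, and it identifies the dioperad of lowest cohomology groups with $\Frob\{-d\}$.

Taking $M=S^d$ and restricting, we get the same identification for $\bR^d$, and therefore for every $M$. For $M=\bR^d$ there is no other cohomology.
\end{proof}

\subsection{The additivity theorem}

We recall two results of Lurie, valid for any symmetric monoidal $\infty$-category $\cA$. Let $\cB$ be the basis of all open disks in a $d$-manifold $M$. First, the $\cB$-algebras in $\cA$ which invert inclusions of disks form the $\infty$-category $\Alg_{\bE_M}(\cA)$, and $\bE_{\bR^d}\simeq\bE_d$ \cite[Theorem 5.4.5.9]{HA}. Second, $SO(d)$ acts on $\Alg_{\bE_d}(\cA)$ over $\cA$, and for oriented $M$
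\begin{equation}\label{eqn:sections}
\Alg_{\bE_M}(\cA)\simeq\lim_{x\in M}\Alg_{\bE_d}(\cA),
\end{equation}
where the diagram is induced by this action and the tangent bundle \cite[\S5.4.2, Remark 5.4.5.2]{HA}.

A functor $\cB\to\Mod_k$ inverts all inclusions exactly when it is $F_c|_\cB$ for a locally constant sheaf $F$. By conservativity, $\Alg_{\bE_M}(\Alg_\zP)$ is therefore the full subcategory $\Fact^{\mathrm{lc}}_M(\zP)$ of objects with locally constant underlying sheaves. In particular Lemma \ref{lm:frob} defines an object
\[
\fF_d\in\Alg_{\bE_d}(\Alg_{\Frob\{-d\}})
\]
with underlying complex $\Gamma_c(\bR^d;k)=k[-d]$.

\begin{thm}\label{thm:add}
For every dioperad $\zP$, the symmetric monoidal functor
\[
\Phi_d=\fF_d\otimes-\ \colon\ \Alg_\zP\longrightarrow\Alg_{\bE_d}(\Alg_{\zP\{-d\}})
\]
is an equivalence. It is canonically $SO(d)$-equivariant for the trivial action on $\Alg_\zP$.
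\end{thm}
\begin{proof}
We check that $\Phi_d$ is an equivalence on spaces of $q$-simplices. On underlying objects it is the equivalence between complexes and constant sheaves on $\bR^d$. So we may work over a fixed $V\colon[q]\to\Mod_k^S$. Let $\underline V$ be the associated family of diagrams of constant sheaves. By \eqref{eqn:fibre} and Theorem \ref{thm:verdier}, the map on fibres is
\[
\Map_S(\zP,\End(V))\simeq\Map_S\bigl(\zP\{-d\},\zE_{\bR^d}\otimes\End(V)\bigr)
\longrightarrow\Map_S\bigl(\zP\{-d\},\underline V^*\zV^{[q]}_{\bR^d}\bigr),
\]
where the first equivalence comes from Lemma \ref{lm:frob}. Fix a biprofile, and let $V'$ and $V''$ be the tensor products of its inputs and of its outputs. By Remark \ref{rk:natural}, the morphism inducing the second map is given in this biprofile by the canonical map
\[
\Hom(k,\delta^!k)\otimes\Nat_{[q]}(V',V'')\longrightarrow\Hom(\underline V',\delta^!\underline V''),
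\]
whose target is computed in $[q]$-diagrams of sheaves. The functor $\delta^!$ shifts constant sheaves by $-d(n-1)$, and the constant sheaf functor on $\bR^d$ is fully faithful. So this map is an equivalence, both sides being $\Nat_{[q]}(V',V'')[-d(n-1)]$.

For the equivariance, consider the fibre of $\Alg_{\bE_d}(\Alg_{\Frob\{-d\}})^\simeq\to\Mod_k^\simeq$ over $k[-d]$. The group $SO(d)$ acts on it, and it is discrete by Lemma \ref{lm:frob}. Since $SO(d)$ is connected, the point $\fF_d$ of this fibre has a unique structure of homotopy fixed point. Tensoring with a homotopy fixed point is an equivariant functor.
\end{proof}

Taking the limit \eqref{eqn:sections}, we obtain the global statement.

\begin{cor}\label{cor:manifold}
For an oriented $d$-manifold $M$ there is an equivalence
\[
\Phi_M\colon\Fun(M,\Alg_\zP)\xrightarrow{\ \simeq\ }\Fact_M^{\mathrm{lc}}(\zP\{-d\}),
\]
which is natural in $\zP$ and preserves underlying local systems. In particular, the full subdioperad of $\zV_M$ on local systems is the twist $\zU_M\{-d\}$ of the dioperad of local systems.
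\end{cor}

\begin{ex}
A homotopy Lie bialgebra is the same as an $\bE_d$-algebra in homotopy Lie bialgebras with cobracket of degree $d$. The same holds for infinitesimal bialgebras, and for nonunital double Poisson algebras, where the twist raises the degree of the double bracket by $d$.
\end{ex}

\begin{rk}\label{rk:constants}
The theorem fails if operations without inputs are allowed. For the dioperad freely generated by one constant, both $\Alg_\zP$ and $\Alg_{\zP\{-1\}}$ are the $\infty$-category of complexes under $k$, and $\oplus$ is the cartesian product. The unit of an $\bE_1$-algebra trivializes the constant, so the $\bE_1$-algebras form the $\infty$-category $\Mod_k$. This has a zero object, whereas $\Alg_\zP$ does not.
\end{rk}

\subsection{Integration}

For $A\in\Fun(M,\Alg_\zP)$, let $\int_MA$ be the pushforward of $\Phi_M(A)$ to a point. It is a $\zP\{-d\}$-algebra with underlying complex $\Gamma_c(M;A)$. By Lemma \ref{lm:alg}, the theory of factorization homology of \cite[\S5.5]{HA} and \cite{AF} applies to $\Alg_{\zP\{-d\}}$. The canonical map from the factorization homology of $\Phi_M(A)$ to $\int_MA$ is an equivalence, because by Lemma \ref{lm:basis} it is so on underlying complexes.

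In the next statement, we identify $\Frob\{-j\}\otimes\Frob\{-e\}$ with $\Frob\{-j-e\}$ using the signs for which the K\"unneth isomorphism preserves the Poincar\'e duality operations.

\begin{prop}\label{prop:fubini}
Let $j,e\geq1$. Let $N$ be an oriented $j$-manifold and $A\in\Fun(N,\Alg_\zP)$. The pushforward of $\Phi_{N\times\bR^e}(A)$ to $\bR^e$ is $\Phi_e(\int_NA)$.
\end{prop}
\begin{proof}
By Dunn additivity, $\fF_j\otimes\fF_e$ is an $\bE_{j+e}$-algebra in $\Alg_{\Frob\{-j-e\}}$. It lies in the same discrete fibre as $\fF_{j+e}$. Its factorization homology over the torus $T^j\times T^e$ is the tensor product of those of $\fF_j$ over $T^j$ and of $\fF_e$ over $T^e$. It thus induces on $H^*(T^{j+e})$ the same operations as $\fF_{j+e}$. By Lemma \ref{lm:frob} the two algebras agree, and by discreteness they agree $SO(j)$-equivariantly.

So $\Phi_{N\times\bR^e}(A)$ is obtained by applying $\Phi_e$ to the values of $\Phi_N(A)$. Finally, $\Phi_e$ is symmetric monoidal and preserves sifted colimits, so it commutes with factorization homology over $N$.
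\end{proof}

\section{Coisotropic structures from boundaries}

In this section we compute the Verdier dioperad of a half-line and deduce Theorem \ref{thm:C}.

\subsection{Modules as coisotropic structures}

Let $W\subset V$ be a subcomplex, or a family of subcomplexes indexed by the colors of $\zP$. Put
\[
\End(V,W)(m,n)=\ker\Bigl(\Hom(V^{\otimes m},V^{\otimes n})\longrightarrow\Hom\bigl(W^{\otimes m},(V/W)^{\otimes n}\bigr)\Bigr).
\]
This is a subdioperad of $\End(V)$. Indeed, consider a composite along one edge, take all inputs in $W$, and project all outputs to $V/W$. The condition on the first operation forces the connecting edge into $W$, and the condition on the second then gives zero.

\begin{df}\label{df:cois}
Let $A\colon\zP\to\End(V)$ be a $\zP$-algebra. The space of \emph{coisotropic structures} on $W\subset V$ is the fibre over $A$ of
\[
\Map_S(\zP,\End(V,W))\longrightarrow\Map_S(\zP,\End(V)).
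\]
For an arbitrary map $W\to V$, we first replace it by a quasi-isomorphic injection.
\end{df}

\begin{ex}
Suppose that the operations of $\zP$ are generated by the Taylor coefficients of the multibrackets of a homotopy Poisson structure on $\widehat{\mathrm{Sym}}(V)$. Then $A$ factors strictly through $\End(V,W)$ exactly when the ideal generated by $W$ is closed under all multibrackets. This is the usual coisotropic condition.
\end{ex}

In $(\Mod_k,\oplus)$, a module over a complex is simply a map out of it. In particular, $(V/W)[-1]$ is a module over $V[-1]$.

\begin{thm}\label{thm:modules}
The space of coisotropic structures on $W\subset V$ is equivalent to the space of lifts of $(V/W)[-1]$ to a $\Phi_1(A)$-module in $\Alg_{\zP\{-1\}}$.
\end{thm}
\begin{proof}
Let $X=[0,\infty)$, and let $\cB$ consist of all intervals $(s,t)$ and $[0,t)$ with $0\leq s<t\leq\infty$. A $\cB$-algebra which inverts inclusions between intervals of the same kind is the same as an $\bE_1$-algebra together with a pointed module \cite[\S6]{Gin}, \cite{KSW}. Here the pointing is no additional datum, since the unit is initial.

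A sheaf $F$ on $X$ which is constant on $(0,\infty)$ is given by the map $F_0\to F_\eta$ from its stalk at $0$ to its generic stalk. Let $\overline F$ be the cofibre of this map. The cosheaf $F_c$ takes the value $F_\eta[-1]$ on intervals of the first kind, and $\overline F[-1]$ on those of the second. Let $F_{V,W}$ be the sheaf given by $W\to V$. By Theorem \ref{thm:verdier}, it suffices to construct an equivalence
\begin{equation}\label{eqn:halfline}
\End(V,W)\{-1\}\simeq F_{V,W}^*\zV_X
\end{equation}
under which restriction to $(0,\infty)$ becomes the inclusion in $\End(V)\{-1\}$.

\paragraph{Step 1: the complexes of operations.}
The functor $\cB\to[1]$ recording the kind of an interval has a fully faithful right adjoint, with values $(0,\infty)$ and $X$. For sheaves as above, the middle term of \eqref{eqn:operations} can therefore be computed on $[1]$. This gives
\begin{equation}\label{eqn:halfops}
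\zV_X(\underline F;\underline G)\simeq
\fib\Bigl(\Hom\bigl(\textstyle\bigotimes_iF_{i,\eta},\bigotimes_jG_{j,\eta}\bigr)\to
\Hom\bigl(\bigotimes_iF_{i,0},\bigotimes_j\overline G_j\bigr)\Bigr)[1-n].
\end{equation}
Restriction to $(0,\infty)$ is the projection to the first $\Hom$.

\paragraph{Step 2: two generating colors.}
Let $a=k_X$, and let $b$ be the constant sheaf on $(0,\infty)$ extended by zero. Then $\overline a=0$ and $b_0=0$. By \eqref{eqn:halfops}, a complex of operations between these colors vanishes if all inputs are $a$ and all outputs are $b$. In every other case, restriction to $(0,\infty)$ is an equivalence on it.

Let $\Frob^\triangleleft$ be the dioperad with colors $a,b$ which is $0$ in the first case and $k$ in the second, with the composition of $\Frob$. By Lemmas \ref{lm:discrete} and \ref{lm:frob}, restriction identifies the operations on $a,b$ with $\Frob^\triangleleft\{-1\}$. The pairing \eqref{eqn:pairing} now gives a morphism
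\[
(\Frob^\triangleleft\otimes\zU_0)\{-1\}\longrightarrow\zV_X,
\]
compatible with restriction to $(0,\infty)$. By \eqref{eqn:halfops} and Remark \ref{rk:natural}, it is an equivalence on all complexes of operations.

\paragraph{Step 3: extensions.}
For a dioperad $\zQ$, let $\Tw\zQ$ be the following dioperad. Its colors are those of $\zQ$, together with the formal sums $(x\oplus y,\tau)$, where $\tau\in\zQ(y;x)$ is closed of degree $1$. Its operations are matrices of operations of $\zQ$. The differential is $d+[\tau,-]$, where $\tau$ acts on all outputs and all inputs. The two terms coming from a connecting edge cancel, so this differential is a derivation.

A finite filtration argument shows that if a morphism is a quasi-isomorphism on operations, then so is its image under $\Tw$. If the dg category underlying $\zQ$ is stable, then $\zQ\to\Tw\zQ$ is an equivalence. Moreover $\Tw$ commutes with twisting. Step 2 thus yields a morphism $\Tw(\Frob^\triangleleft\otimes\zU_0)\{-1\}\to\zV_X$ which is an equivalence on operations.

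Choose a graded splitting $V=W\oplus V/W$. Let $\tau$ be the component $V/W\to W$ of the differential, tensored with the unary operation $b\to a$. The color $\bigl(a\otimes W\oplus b\otimes(V/W),\tau\bigr)$ is sent to $F_{V,W}$. Its operations are the maps $V^{\otimes m}\to V^{\otimes n}$ whose block $W^{\otimes m}\to(V/W)^{\otimes n}$ vanishes, with their usual differential and composition. This is $\End(V,W)$, and forgetting the distinction between $a$ and $b$ is its inclusion in $\End(V)$. We have obtained \eqref{eqn:halfline}.
\end{proof}

\subsection{Manifolds with boundary}

\begin{thm}\label{thm:relative}
Let $M$ be a compact oriented manifold of dimension $d\geq2$, with interior $M^\circ$ and boundary $N$. Orient $N$ so that a collar $N\times(0,\infty)\subset M^\circ$, with $\infty$ at the boundary, preserves orientations. Let $A\in\Fun(M,\Alg_\zP)$.
\begin{enumerate}
\item The $\zP\{-d\}$-algebra $\int_{M^\circ}A$ is a module over $\Phi_1(\int_NA)$. Equivalently, the restriction $C^*(M;A)\to C^*(N;A)$ has a coisotropic structure relative to the $\zP\{1-d\}$-algebra $\int_NA$.
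\item If $M\cup_NM'$ is a closed oriented manifold to which $A$ is extended, then $\int_{M\cup_NM'}A$ is the relative tensor product of $\int_{M^\circ}A$ and $\int_{M'^\circ}A$ over $\Phi_1(\int_NA)$ in $(\Alg_{\zP\{-d\}},\oplus)$.
\end{enumerate}
\end{thm}
\begin{proof}
Let $g\colon M^\circ\to[0,\infty)$ be the projection on the collar and zero elsewhere. It is proper, and the sheaf $g_!A$ is given by the restriction map $C^*(M;A)\to C^*(N;A)$. By Corollary \ref{cor:push}, this sheaf underlies the factorization $\zP\{-d\}$-algebra $g_!\Phi_{M^\circ}(A)$. Its value on $[0,\infty)$ is $\int_{M^\circ}A$, and its restriction to $(0,\infty)$ is $\Phi_1(\int_NA)$ by Proposition \ref{prop:fubini}. Theorem \ref{thm:modules}, applied to $\zP\{1-d\}$, gives (1). With these identifications, (2) is excision for factorization homology \cite[Lemma 3.18]{AF}.
\end{proof}

\section{Application to the Poisson AKSZ construction}

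In this last section the monoidal structure is the tensor product of Poisson algebras. We first show that Poisson additivity is $SO(d)$-equivariant, and then prove Theorem \ref{thm:D}.

\subsection{Recollections on shifted Poisson structures}

Let $\bP_m$ be the Hopf operad of unital Poisson algebras with bracket of degree $1-m$. For a presentably symmetric monoidal $k$-linear $\infty$-category $\cM$, put
\[
\cA(\cM)=\Alg_{\bE_d}\bigl(\Alg_{\bP_m}(\cM),\otimes\bigr).
\]
Poisson additivity \cite[Theorem 2.22]{Saf} is an equivalence $\Alg_{\bP_{m+d}}(\cM)\simeq\cA(\cM)$ over $\CAlg(\cM)$. We use it for $\Mod_k$ and, as in \cite{HMS}, for the categories $\cM_\cZ$ below.

We recall the following from \cite{CPTVV} and \cite[\S1.2 and \S3]{HMS}. Stacks are derived Artin stacks locally of finite presentation.
\begin{itemize}
\item Each stack $\cZ$ has an associated $\infty$-category $\cM_\cZ$ as above, contravariant in $\cZ$, and a commutative algebra $\cP_\cZ^\infty\in\cM_\cZ$. A map $g\colon\cZ'\to\cZ$ induces $g^*\cP^\infty_\cZ\to\cP^\infty_{\cZ'}$. This construction sends the point to the unit and pullback squares to pushout squares.
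\item An $s$-shifted Poisson structure on $\cZ$ is a lift of $\cP_\cZ^\infty$ to a $\bP_{s+1}$-algebra.
\item A coisotropic structure on a span $\cZ_0\leftarrow\cZ\to\cZ_1$ between $s$-shifted Poisson stacks is a lift of $\cP^\infty_\cZ$ to a bimodule in $\Alg_{\bP_s}(\cM_\cZ)$ over the pullbacks of $\cP^\infty_{\cZ_0}$ and $\cP^\infty_{\cZ_1}$. Such spans are composed by fibre products and relative tensor products. They form a symmetric monoidal category $h\mathrm{CoisCorr}_1^s$.
\end{itemize}

\subsection{Equivariance of Poisson additivity}

\begin{prop}\label{prop:poisson}
The action of $SO(d)$ on $\cA(\cM)$ has a trivialization over $\CAlg(\cM)$ which is natural in $\cM$.
\end{prop}
\begin{proof}
Let $\Gr$ be the symmetric monoidal $\infty$-category of complexes with an additional grading by nonnegative weights. Giving the bracket weight $1$ makes $\bP_m$ a Hopf operad in $\Gr$. So $\cA(\cM)$ is defined for every presentably symmetric monoidal $\cM$ under $\Gr$. The $k$-linear case is recovered through the functor $\Gr\to\Mod_k$ which sums all weights.

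The forgetful functor $\cA(\cM)\to\cM$ is a conservative functor of presentable $\infty$-categories which preserves limits and sifted colimits. It is therefore monadic. A symmetric monoidal left adjoint $\cM\to\cM'$ under $\Gr$ and its lax monoidal right adjoint induce an adjunction between $\cA(\cM)$ and $\cA(\cM')$, in which both functors commute with the forgetful functors. Hence the monad is natural in $\cM$.

Natural endofunctors of $\cM$ are symmetric sequences in $\Gr$, since these form the free presentably symmetric monoidal $\infty$-category under $\Gr$ on one object. Composition of endofunctors corresponds to the composition product (see \cite[\S3]{BCN}). Thus $\cA(\cM)\simeq\Alg_Q(\cM)$ for an operad $Q$ in $\Gr$. The action of $SO(d)$ comes from an action on $Q$ under the commutative operad.

We claim that the weight of a class in $H^*Q$ determines its degree. Base change along the functor $\Gr\to\Mod_k$ which extracts weight $0$ turns $\bP_m$ into the commutative operad. Since $\bE_d$-algebras in commutative algebras are commutative algebras, the weight $0$ part of $Q$ is the commutative operad. Base change along the sum of all weights, together with Poisson additivity, identifies the monad of $Q$ on $\Mod_k$ with that of $\bP_{m+d}$. In characteristic zero a graded operad is determined by its monad, so $H^*Q\cong\bP_{m+d}$ after forgetting weights.

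It follows that $H^*Q$ is generated by the unit and by its two-dimensional binary part. The unit and one binary operation have weight $0$ and degree $0$. The remaining homogeneous binary operation has some weight $w>0$ and degree $1-m-d$. Every class of weight $v$ therefore has degree $(1-m-d)v/w$, which proves the claim.

The symmetric sequences with this property are closed under the composition product, because $k$ has characteristic zero. Mapping spaces between them are discrete, because in each arity and weight both sides lie in the same single degree. So the action on $Q$ is a functor from $BSO(d)$ to an ordinary category. As $BSO(d)$ is simply connected, this functor is canonically constant.
\end{proof}

\subsection{The field theory}

For a space $U$ of finite homotopy type, we write $\cX^U=\Map(U_B,\cX)$. This is a finite limit of copies of $\cX$.

\begin{thm}\label{thm:aksz}
Let $\cX$ be an $s$-shifted Poisson stack and let $d\geq1$. Factorization homology of the $\bP_{s+1}$-algebra $\cP_\cX^\infty$ defines a symmetric monoidal functor
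\[
\mathrm{Cob}_d^{\mathrm{or}}\longrightarrow h\mathrm{CoisCorr}_1^{s-d+1}.
\]
It sends a closed oriented $(d-1)$-manifold $N$ to $\cX^N$, and an oriented cobordism $M$ from $N_0$ to $N_1$ to the span $\cX^{N_0}\leftarrow\cX^M\to\cX^{N_1}$. For closed $M$, the result is an $(s-d)$-shifted Poisson structure on $\cX^M$.
\end{thm}
\begin{proof}
Put $m=s+1-d$. By Poisson additivity, the Poisson structure makes $\cP_\cX^\infty$ an object of $\cA(\cM_\cX)$.

Let $U$ be an oriented $d$-manifold of finite homotopy type, and let $\cZ\to\cX^U$ be a map of stacks. The evaluation maps $\ev_u\colon\cZ\to\cX$ give a functor
\[
U\longrightarrow\cA(\cM_\cZ),\qquad u\longmapsto\ev_u^*\cP_\cX^\infty .
\]
By Proposition \ref{prop:poisson} and \eqref{eqn:sections}, this is an $\bE_U$-algebra in $\Alg_{\bP_m}(\cM_\cZ)$. Let $\mathcal O_\cZ(U)$ be its factorization homology. It is functorial for oriented open embeddings, and takes disjoint unions to tensor products. It commutes with pullback in $\cZ$, because pullback functors are symmetric monoidal and preserve colimits.

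The forgetful functor to $\CAlg(\cM_\cZ)$ is symmetric monoidal and preserves sifted colimits, and the tensor product of commutative algebras is the coproduct. So the commutative algebra underlying $\mathcal O_\cZ(U)$ is $\colim_{u\in U}\ev_u^*\cP_\cX^\infty$. Since $\cP^\infty$ turns finite limits into finite colimits, this is the pullback of $\cP^\infty_{\cX^U}$ to $\cZ$, naturally in $U$.

Take first $U=N\times\bR$ and $\cZ=\cX^N$. Varying the interval makes $\mathcal O_\cZ(N\times\bR)$ an $\bE_1$-algebra in $\bP_m$-algebras which lifts $\cP^\infty_{\cX^N}$. This is an $m$-shifted Poisson structure on $\cX^N$.

Next let $M$ be a cobordism and $\cZ=\cX^M$. The collars make $\mathcal O_\cZ(M^\circ)$ a bimodule over $\mathcal O_\cZ(N_0\times\bR)$ and $\mathcal O_\cZ(N_1\times\bR)$, which are the pullbacks of the algebras just constructed. Its underlying bimodule in commutative algebras is the one defined by the span $\cX^{N_0}\leftarrow\cX^M\to\cX^{N_1}$. We have thus obtained a coisotropic structure on this span. Up to equivalence it depends only on the diffeomorphism class of $M$ relative to its boundary, and a cylinder gives the regular bimodule.

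Finally, for a composite cobordism we have $\cX^{M\cup_NM'}\simeq\cX^M\times_{\cX^N}\cX^{M'}$. Over this stack $\cZ$, excision \cite[Lemma 3.18]{AF} gives an equivalence
\[
\mathcal O_\cZ\bigl((M\cup_NM')^\circ\bigr)\simeq
\mathcal O_\cZ(M^\circ)\otimes_{\mathcal O_\cZ(N\times\bR)}\mathcal O_\cZ(M'^\circ),
\]
compatible with the actions of the two outer collars. The right hand side is the composite in $h\mathrm{CoisCorr}_1^m$. Disjoint unions go to products of stacks and to tensor products of algebras and bimodules, so the functor is symmetric monoidal. If $M$ is closed, the bimodule is simply a $\bP_m$-algebra lifting $\cP^\infty_{\cX^M}$, that is, an $(s-d)$-shifted Poisson structure.
\end{proof}

\end{document}
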